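\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\done}{$\Box$\vspace{4mm}}

\begin{document}
\title{Large self-similar solutions and scattering for the defocusing, cubic, nonlinear Schr{\"o}dinger equation when $n = 3$ via compensated integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We construct global solutions of the defocusing cubic Schr{\"o}dinger equation on $\R^{3}$ for all data in a scale-invariant space that contains $a(x/|x|)/|x|$ for every $a \in H^{s}(S^{2})$, $s > 3/2$. No smallness or symmetry is assumed. Homogeneous data of any size produce self-similar solutions. Data in $\dot{H}^{1/2}$ with a tail in this space scatter, even when the mass is infinite. The proof applies Serre's compensated integrability after a pseudoconformal transformation.\vspace{5mm}

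\section{Introduction}
This paper concerns the initial value problem
\begin{equation}\label{1.1}
i u_{t} + \Delta u = F(u) = |u|^{2} u, \qquad u(0,x) = u_{0}(x), \qquad x \in \R^{3}.
\end{equation}
The equation and the $\dot{H}^{1/2}$ norm of the data are invariant under
\begin{equation}\label{1.2}
u(t,x) \mapsto \mu u(\mu^{2} t, \mu x), \qquad \mu > 0.
\end{equation}

\begin{theorem}\label{tloc}
Each $u_{0} \in \dot{H}^{1/2}$ generates a unique maximal solution $u \in C_{t} \dot{H}^{1/2} \cap L_{t, loc}^{8} L_{x}^{4}$ on an interval $[0, T_{\ast})$. If $\| u \|_{L_{t}^{8} L_{x}^{4}([0, T_{\ast}) \times \R^{3})} < \infty$, then $T_{\ast} = \infty$ and $e^{-it \Delta} u(t)$ converges in $\dot{H}^{1/2}$ as $t \rightarrow \infty$.
\end{theorem}

\pf See \cite{CaWe1}. The last assertion follows from the Strichartz estimates and $\| |\nabla|^{1/2} F(u) \|_{L_{t}^{8/5} L_{x}^{4/3}} \lesssim \| u \|_{L_{t}^{8} L_{x}^{4}}^{2} \| |\nabla|^{1/2} u \|_{L_{t}^{8/3} L_{x}^{4}}$. \done

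\noindent The mass and the energy,
\begin{equation}
\int |u|^{2} dx, \qquad \frac{1}{2} \int |\nabla u|^{2} dx + \frac{1}{4} \int |u|^{4} dx,
\end{equation}
are conserved, but neither is scale-invariant. Every solution in Theorem \ref{tloc} is expected to be global and to scatter, and \cite{KM} proved this for solutions that remain bounded in $\dot{H}^{1/2}$. Unconditional results in $H^{s}$ began with \cite{B} and \cite{CKSTT1}. Scattering was proved for $s > 4/5$ in \cite{CKSTT2}, for $s > 5/7$ in \cite{D1}, for $s > 49/74$ in \cite{Su}, for radial data and $s > 1/2$ in \cite{D2}, and for all data with $s > 1/2$ in \cite{SZ}. These scattering results all require finite mass.

Less is known when the data are critical at spatial infinity. Global existence in $W^{7/6, 11/7}$ was proved in \cite{D3}, and scattering for radial data in a critical Besov space in \cite{D4}; see also \cite{SW}. The model critical data are $a(x/|x|)/|x|$, which have infinite mass, infinite energy and infinite $\dot{H}^{1/2}$ norm. For small $a$ they generate self-similar solutions \cite{CaWe2}. For large $a$ the contraction argument fails even for short times, because rescaling does not change the data. The corresponding problem for the Navier--Stokes equations was solved in \cite{JS}. To our knowledge it has remained open for $(\ref{1.1})$ without radial symmetry.

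We work in the scale-invariant space $X$ with norm
\begin{equation}\label{1.4}
\| \varphi \|_{X} = \| x \varphi \|_{L^{\infty}} + \sup_{N > 0} N^{3/2} \| P_{N} (x \varphi) \|_{L^{2}},
\end{equation}
where $P_{N}$ is a Littlewood--Paley projection. It contains $a(x/|x|)/|x|$ for all $a \in H^{s}(S^{2})$, $s > 3/2$, and every $\varphi$ with $|\partial^{\alpha} \varphi| \lesssim |x|^{-1 - |\alpha|}$ for $|\alpha| \leq 2$. Let $J = J(t) = x + 2it \nabla$. We say that a solution on an interval $I \subset (0, \infty)$ has \emph{far field} $\varphi$ if
\begin{equation}\label{1.5}
u - e^{it \Delta} \varphi, \quad J(u - e^{it \Delta} \varphi) \in L_{loc}^{\infty}(I; L^{2}).
\end{equation}

\noindent Our main result is

\begin{theorem}\label{tmain}
Let $\varphi \in X$ and $A = 1 + \| \varphi \|_{X}$. There is a solution of $(\ref{1.1})$ on $(0, \infty)$ with far field $\varphi$ such that, for all $t > 0$,
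\begin{equation}\label{1.6}
\| u(t) - \varphi \|_{L^{2}} \lesssim A^{28} t^{1/4}, \qquad t^{1/8} \| u(t) \|_{L^{4}} + t^{1/4} \| u(t) \|_{L^{6}} \lesssim A^{91}.
\end{equation}
If $\varphi$ is homogeneous of degree $-1$, then $u$ can be chosen self-similar:
\begin{equation}
u(t,x) = t^{-1/2} U(x / \sqrt{t}), \qquad U \in C^{\infty}(\R^{3}).
\end{equation}
\end{theorem}

\noindent The first bound in $(\ref{1.6})$ shows that $u$ has initial data $\varphi$. The same a priori estimate gives scattering at the critical regularity.

\begin{theorem}\label{tscat}
Suppose $u_{0} \in \dot{H}^{1/2}$ and $\langle x \rangle (u_{0} - \varphi) \in L^{2}$ for some $\varphi \in X$. Then the solution of $(\ref{1.1})$ is global, and there are $u_{\pm} \in \dot{H}^{1/2}$ with
\begin{equation}
\lim_{t \rightarrow \pm \infty} \| u(t) - e^{it \Delta} u_{\pm} \|_{\dot{H}^{1/2}} = 0.
\end{equation}
If $u_{0} \in \dot{H}^{1/2} \cap X$, then
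\begin{equation}\label{1.9}
\| u \|_{L_{t}^{8} L_{x}^{4}(\R \times \R^{3})} \lesssim (1 + \| u_{0} \|_{X} + \| u_{0} \|_{\dot{H}^{1/2}})^{114}.
\end{equation}
\end{theorem}

\noindent For example, $u_{0}$ may be an arbitrary $\dot{H}^{1/2}$ function in a ball, with a tail $a(x/|x|)/(|x| \log |x|)$ where $a \neq 0$ is smooth. Such data belong to no $\dot{H}^{s}$ with $s < 1/2$. Finally, a small far field determines the asymptotics, however large the solution is.

\begin{theorem}\label{tstab}
There is $\epsilon_{0} > 0$ with the following property. If $\| \varphi \|_{X} \leq \epsilon_{0}$, then any two solutions $u, u'$ with far field $\varphi$ extend to $t = +\infty$, and $e^{-it \Delta}(u - u')$ converges in $L^{2}$. If $\varphi$ is also homogeneous, there is exactly one self-similar solution with far field $\varphi$. Every other solution with this far field differs from it by a free $L^{2}$ wave and an error that tends to zero in $L^{2}$.
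\end{theorem}

\noindent \textbf{Remark:} We do not prove scattering for every $u_{0} \in \dot{H}^{1/2}$. The condition $\varphi \in X$ ties the low frequencies of the data to one center, and the proof uses this. We also do not claim uniqueness at $t = 0$ for large singular data in Theorem \ref{tmain}. The exponents in $(\ref{1.6})$ and $(\ref{1.9})$ have not been optimized.\vspace{4mm}

\noindent We write $u = z + v$, where $z$ is the part of $\varphi$ lying far outside the ball $|x| \leq \sqrt{t}$, and estimate the pseudoconformal energy $P$ of $v$. Splitting the solution and using the law of \cite{GV} on one piece is the strategy of \cite{D4}. A cutoff of large homogeneous data far from the origin was used for Navier--Stokes in \cite{BT}. H{\"o}lder's inequality gives roughly $\frac{d}{dt} P \lesssim A P / t$. This allows $P$ to grow like $t^{CA}$, whereas scaling requires $t^{3/2}$.

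The new step removes the large constant. After a pseudoconformal transformation, we apply Serre's inequality \cite{Se1}, \cite{Se2} to a mollified mass-momentum tensor of $v$. It shows that the potential energy of a very large solution is, on average in time, a negative power of its size times $P$. The increments of $P$ and of the mass are then negligible for every $A$. Degree theory turns this bound into self-similar solutions, as in \cite{JS}.

Section 2 collects the tools, and $\S 3$ contains the local theory. The mass and energy increments are computed in $\S 4$, and the spacetime estimate that controls them is proved in $\S 5$. We iterate over dyadic times in $\S 6$, construct self-similar solutions in $\S 7$, and prove Theorems \ref{tscat} and \ref{tstab} in $\S 8$.

\section{Preliminaries}
Fix a smooth, radial, nonincreasing $\chi$ that equals $1$ for $|x| \leq 1$ and $0$ for $|x| \geq 2$. For $N > 0$ put $P_{\leq N} = \chi(D/N)$ and $P_{N} = P_{\leq N} - P_{\leq N/2}$. We write $\| \cdot \|_{q}$ for the $L^{q}(\R^{3})$ norm. Implicit constants are absolute unless stated otherwise.

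To check the examples following $(\ref{1.4})$, write $x \varphi = \sum_{j} b_{j}(2^{-j} x)$, where the $b_{j}$ are supported in a fixed annulus and bounded in $H^{s}$, $s > 3/2$. Then $x \varphi$ is bounded, and $\| P_{N}(x \varphi) \|_{2} \lesssim \sum_{j} 2^{3j/2} \min \{ 1, (2^{j} N)^{-s} \} \lesssim N^{-3/2}$.\vspace{4mm}

\noindent \textbf{Strichartz Estimates:} We use the estimates of \cite{KT} for the pairs $(\infty, 2)$, $(8/3, 4)$ and $(2,6)$. The dispersive estimate
\begin{equation}\label{2.1}
\| e^{it \Delta} f \|_{4} \lesssim |t|^{-3/4} \| f \|_{4/3}
\end{equation}
and the Hardy--Littlewood--Sobolev inequality also give
\begin{equation}\label{2.2}
\Big\| \int_{t_{1}}^{t} e^{i(t - t') \Delta} G(t') dt' \Big\|_{L_{t}^{8} L_{x}^{4}} \lesssim \| G \|_{L_{t}^{8/3} L_{x}^{4/3}}.
\end{equation}

\noindent \textbf{Pseudoconformal Transformation:} The operator $J$ commutes with $i \partial_{t} + \Delta$ and equals $2it e^{i|x|^{2}/4t} \nabla e^{-i|x|^{2}/4t}$. Consequently
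\begin{equation}\label{2.3}
\| f \|_{6} \lesssim t^{-1} \| Jf \|_{2}, \qquad J F(f) = 2 |f|^{2} Jf - f^{2} \overline{Jf}.
\end{equation}
For $t > 0$ define $\tilde{u}$ by
\begin{equation}\label{2.4}
u(t,x) = t^{-3/2} e^{i|x|^{2}/4t} \tilde{u}(\tau, y), \qquad \tau = -1/t, \qquad y = x/t.
\end{equation}
Then $\| \tilde{u} \|_{2} = \| u \|_{2}$ and $\| \nabla \tilde{u} \|_{2} = \frac{1}{2} \| Ju \|_{2}$. If $(i \partial_{t} + \Delta) u = G$, then $(i \partial_{\tau} + \Delta) \tilde{u} = t^{2} \tilde{G}$.\vspace{4mm}

\noindent \textbf{Compensated Integrability}

\begin{theorem}\label{tserre}
Let $S \in L^{1}(\R^{4})$ take values in the nonnegative symmetric $4 \times 4$ matrices. Suppose the divergence of the first row is a measure of total variation at most $m$, and the divergences of the other rows are measures of total variation at most $B$. Then
\begin{equation}
\int_{\R^{4}} (\det S)^{1/3} \lesssim m^{1/3} B.
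\end{equation}
\end{theorem}

\pf Serre's inequality \cite{Se1}, \cite{Se2} bounds the integral by $C (m + B)^{4/3}$. Apply it to $\Lambda S(\Lambda^{-1} \cdot) \Lambda$, where $\Lambda = \operatorname{diag}(\mu, 1, 1, 1)$. This gives $\mu^{5/3} \int (\det S)^{1/3} \lesssim (\mu^{2} m + \mu B)^{4/3}$. Take $\mu = B/m$. \done

\noindent \textbf{The Far Field:} Given $\varphi \in X$ and $r, h > 0$, let
\begin{equation}
b = x \varphi, \qquad b_{h} = P_{\leq 1/h} b, \qquad \kappa_{r} = (1 - \chi(x/r)) \frac{x}{|x|^{2}}, \qquad z_{r,h} = \kappa_{r} \cdot b_{h}.
\end{equation}
This construction commutes with $(\ref{1.2})$ if $r$ and $h$ are treated as lengths.

\begin{lemma}\label{lz}
Let $1 \leq r' \leq r$ and $h, h' \in [1,2]$. Put $z = z_{r,h}$ and $d = z_{r,h} - z_{r',h'}$. With constants proportional to $\| \varphi \|_{X}$,
\begin{gather}
|z| + |\nabla z| \lesssim (r + |x|)^{-1}, \qquad \| \langle x \rangle \Delta z \|_{2} + \| \nabla \Delta z \|_{2} \lesssim 1, \label{2.7} \\
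\| \varphi - z \|_{2} + \| d \|_{H^{1}} \lesssim r^{1/2}, \qquad \| x(\varphi - z) \|_{2} + \| x d \|_{2} \lesssim r^{3/2}, \qquad \| d \|_{4} \lesssim 1. \label{2.8}
\end{gather}
\end{lemma}

\pf Normalize $\| \varphi \|_{X} = 1$. Bernstein's inequality and a dyadic summation bound each of
$$\| b_{h} \|_{W^{1, \infty}}, \quad \| \nabla b_{h} \|_{6}, \quad \| \nabla^{2} b_{h} \|_{H^{1}}, \quad \| b - b_{h} \|_{2}, \quad \| b_{h} - b_{h'} \|_{H^{1}}$$
by a constant. By Hardy's inequality, $\| |x|^{-1} \nabla b_{h} \|_{2} \lesssim 1$. Since $|\nabla^{j} \kappa_{r}| \lesssim_{j} (r + |x|)^{-1-j}$, the product rule gives $(\ref{2.7})$. For $(\ref{2.8})$ use
$$\varphi - z = \chi(x/r) \varphi + \kappa_{r} \cdot (b - b_{h}), \qquad d = (\kappa_{r} - \kappa_{r'}) \cdot b_{h'} + \kappa_{r} \cdot (b_{h} - b_{h'}).$$
In each formula the first term is supported in $|x| \leq 2r$. The $L^{4}$ bound follows from $(\ref{2.7})$. \done

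\section{Local Well-posedness}
The degree argument in $\S 7$ needs a cutoff in the nonlinearity. We therefore consider
\begin{equation}\label{3.1}
i u_{t} + \Delta u = w F(u), \qquad w = \sigma \chi \Big( \frac{x}{L \sqrt{t}} \Big), \qquad 0 \leq \sigma \leq 1, \quad 1 \leq L \leq \infty.
\end{equation}
This equation is invariant under $(\ref{1.2})$. The case $\sigma = 1$, $L = \infty$ is $(\ref{1.1})$.

Let $z = z_{r,h}$ for any $r, h > 0$, and put $v = u - z$. By the bounds in Lemma \ref{lz} and Duhamel's formula, $e^{it \Delta} \varphi - z$ and $J(e^{it \Delta} \varphi - z)$ are continuous in $L^{2}$. Thus $u$ has far field $\varphi$ exactly when $v, Jv \in L_{loc}^{\infty} L^{2}$. Let $V = \tilde{v}$ and $Z = \tilde{z}$ be given by $(\ref{2.4})$. Then $(\ref{3.1})$ becomes
\begin{equation}\label{3.2}
i V_{\tau} + \Delta V = \N + f, \qquad \N = g (F(V + Z) - F(Z)), \qquad f = g F(Z) - k,
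\end{equation}
where
\begin{equation}\label{3.3}
g = \sigma |\tau| \chi \Big( \frac{y}{L \sqrt{|\tau|}} \Big), \qquad k = i Z_{\tau} + \Delta Z = t^{2} \widetilde{\Delta z}.
\end{equation}
Note that $g \geq 0$ and $g_{\tau} \leq 0$. The energy of $V$ is
\begin{equation}\label{3.4}
\E = \int |\nabla V|^{2} + \frac{g}{2} |V|^{4} dy = \frac{1}{4} \| Jv \|_{2}^{2} + \frac{t^{2}}{2} \int w |v|^{4} dx =: P(t, v).
\end{equation}

\begin{lemma}\label{llwp}
On compact subintervals of $(-\infty, 0)$, equation $(\ref{3.2})$ is locally well-posed in $H^{1}$, with an existence time that depends on the data only through their norm. Solutions are unique in $L_{\tau}^{\infty} H^{1}$ and lie in $C_{\tau} H^{1} \cap L_{\tau}^{2} W^{1,6}$.
\end{lemma}

\pf We have $Z = t^{3/2} e^{-it|y|^{2}/4} z(ty)$. By $(\ref{2.7})$, on a compact interval $Z$ and $g$ are bounded in $W^{1, \infty}$ and $f$ is bounded in $H^{1}$. Therefore $|\N| + |\nabla \N| \lesssim (1 + |V|^{2})(|V| + |\nabla V|)$, with a constant that depends on these bounds. Kato's contraction argument \cite{Ka} for the cubic equation applies, with the metric of $L_{\tau}^{\infty} L^{2} \cap L_{\tau}^{8/3} L^{4}$. The same difference estimate gives uniqueness. Finally, $V \in L_{\tau}^{\infty} H^{1}$ implies $\N \in L_{\tau}^{\infty}(W^{1, 6/5} + H^{1})$, and the endpoint Strichartz estimate gives the stated regularity. \done

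\noindent The next lemma places the solutions of Theorem \ref{tscat} in this class.

\begin{lemma}\label{lpers}
Let $u_{0}$ and $\varphi$ be as in Theorem \ref{tscat}, let $T < T_{\ast}$, and put $v = u - z_{1,1}$. Then $v, Jv \in C([0,T]; L^{2})$. Their norms are bounded in terms of $T$, $\| \varphi \|_{X}$, $\| \langle x \rangle (u_{0} - \varphi) \|_{2}$ and $\| u \|_{L_{t}^{8} L_{x}^{4}([0,T] \times \R^{3})}$.
\end{lemma}

\pf Write $z = z_{1,1}$. Divide $[0,T]$ into intervals on which $u$ and $z$ have $L_{t}^{8} L_{x}^{4}$ norm at most a small constant $\eta$. Consider one of them, with left endpoint $t_{1}$, and suppose $v(t_{1}), Jv(t_{1}) \in L^{2}$. This holds for the first interval by $(\ref{2.8})$. Form the Picard iterates $u^{(n)}$ with data $u(t_{1})$, starting from $u^{(0)} = z$. By $(\ref{2.2})$ they have $L_{t}^{8} L_{x}^{4}$ norm at most $3 \eta$ and converge to $u$ in that space. The differences $v^{(n)} = u^{(n)} - z$ solve
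$$(i \partial_{t} + \Delta) v^{(n+1)} = \big( F(v^{(n)} + z) - F(z) \big) + \big( F(z) - \Delta z \big).$$
By $(\ref{2.7})$, $F(z) - \Delta z$ and its image under $J$ are bounded in $L^{2}$, and $Jz$ is bounded in $L^{\infty}$. By $(\ref{2.3})$,
$$|J(F(v + z) - F(z))| \lesssim (|v|^{2} + |z|^{2}) |Jv| + (|v| + |z|) |v| |Jz|.$$
Estimate the first term in $L_{t}^{8/5} L_{x}^{4/3}$ and the second in $L_{t}^{1} L_{x}^{2}$. Let $a_{n}$ be the sum of the $L_{t}^{\infty} L_{x}^{2} \cap L_{t}^{8/3} L_{x}^{4}$ norms of $v^{(n)}$ and $Jv^{(n)}$. Then
$$a_{n+1} \leq C \eta^{2} a_{n} + C \| v(t_{1}) \|_{2} + C \| Jv(t_{1}) \|_{2} + C(T, \| \varphi \|_{X}).$$
So $a_{n}$ is bounded, and the bound passes to $v$. Duhamel's formula gives continuity. Repeat on the next interval. \done

\section{Energy Increment}
In this section and the next, $A \geq \max \{ 1, \| \varphi \|_{X} \}$ and
\begin{equation}\label{4.1}
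\lambda \geq \lambda_{0} = C_{0} A^{7}, \qquad L \geq \lambda^{50}, \qquad z = z_{\lambda^{7}, 1},
\end{equation}
where $C_{0}$ is a large absolute constant. We work with $1 \leq t \leq 2$, that is, $-1 \leq \tau \leq -1/2$. The formula for $Z$ and $(\ref{2.7})$ give
\begin{equation}\label{4.2}
\begin{gathered}
|Z| \lesssim \frac{A}{\lambda^{7} + |y|}, \qquad |\nabla Z| \lesssim A, \qquad |Z| |Z_{\tau}| \lesssim A^{2}, \\
\| k \|_{H^{1}} + \| f \|_{H^{1}} \lesssim A, \qquad g \leq 1, \qquad |\nabla g| \lesssim \lambda^{-50}.
\end{gathered}
\end{equation}
For the bound on $f$ we used $\| F(Z) \|_{H^{1}} \lesssim A^{3} \lambda^{-7/2}$.

Let $I = [-1, \tau_{1}]$, $\tau_{1} \leq -1/2$, be an interval on which
\begin{equation}\label{4.3}
\| V \|_{2}^{2} \leq 2 \lambda^{8}, \qquad \E \leq 2 \lambda^{26}.
\end{equation}
By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{4.4}
\int |\nabla g| (|V|^{2} + |V|^{3} + |V|^{4}) dy \lesssim \lambda^{-50} \lambda^{43} \leq 1.
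\end{equation}
The increments will be expressed through
\begin{equation}
Q_{3} = \int_{I} \int g |V|^{3} dy d\tau, \qquad Q_{4} = \int_{I} \int g |V|^{4} dy d\tau.
\end{equation}

\begin{theorem}\label{tinc}
Under $(\ref{4.1})$ and $(\ref{4.3})$,
\begin{align}
\| V(\tau_{1}) \|_{2}^{2} &\leq \| V(-1) \|_{2}^{2} + CA (\lambda^{-7} Q_{3} + \lambda^{4}), \label{4.6} \\
\E(\tau_{1}) &\leq \E(-1) + CA (\lambda^{13} Q_{4}^{1/2} + \lambda^{20}). \label{4.7}
\end{align}
\end{theorem}

\pf Introduce the relative potential
\begin{equation}
W = \frac{1}{2} |V + Z|^{4} - \frac{1}{2} |Z|^{4} - 2 \re (\overline{F(Z)} V) = \frac{1}{2} |V|^{4} + W_{1},
\end{equation}
where $W_{1} = 2 |V|^{2} \re(\bar{Z} V) + 2 (\re \bar{Z} V)^{2} + |Z|^{2} |V|^{2}$. We have $\N = g \partial_{\bar{V}} W$, and $W \geq 0$ by convexity. The derivative of $W$ with respect to $Z$ in a direction $\zeta \in \mathbf{C}$ is
\begin{equation}\label{4.9}
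\partial_{Z} W \cdot \zeta = 2 \re (\bar{\zeta} F(V)) + O(|Z| |\zeta| |V|^{2}).
\end{equation}
Write $\N = g F(V) + \N_{1}$, so that $|\N_{1}| \lesssim g (|Z| |V|^{2} + |Z|^{2} |V|)$.\vspace{3mm}

\noindent \textbf{The mass:} We have $\frac{d}{d\tau} \| V \|_{2}^{2} = 2 \im \int \bar{V} (\N_{1} + f)$. By $(\ref{4.2})$ and $(\ref{4.3})$,
\begin{equation}\label{4.10}
\int_{I} \int |V| |\N_{1} + f| + g |W_{1}| \, dy d\tau \lesssim A (\lambda^{-7} Q_{3} + \lambda^{4}).
\end{equation}
This proves $(\ref{4.6})$.\vspace{3mm}

\noindent \textbf{The energy:} Let $\E' = \int |\nabla V|^{2} + gW$. By Cauchy--Schwarz, $\int g |V|^{3} \lesssim \lambda^{17}$, and so $|\E' - \E| \lesssim A \lambda^{10}$. Equation $(\ref{3.2})$ gives
\begin{equation}\label{4.11}
\frac{d}{d\tau} \E' = 2 \im \int (\nabla \bar{V} \cdot \nabla f + \bar{\N} f) + \int g_{\tau} W + \int g \, \partial_{Z} W \cdot Z_{\tau}.
\end{equation}
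The second integral is nonpositive. Since $|\N| \lesssim g |V|^{3} + |Z|^{2} |V|$, the first is at most a constant times
$$\| \nabla V \|_{2} \| \nabla f \|_{2} + \| g^{1/4} V \|_{4}^{3} \| f \|_{4} + \| V \|_{2} \| f \|_{2} \lesssim A \lambda^{39/2}.$$
In the third integral use $(\ref{4.9})$. The error term contributes $O(A^{2} \lambda^{8})$, by $(\ref{4.2})$. In the main term substitute $Z_{\tau} = i \Delta Z - ik$. The part containing $k$ is $O(\| k \|_{4} \| g^{1/4} V \|_{4}^{3}) = O(A \lambda^{39/2})$. For the remaining part, integrate by parts and use $(\ref{4.4})$:
$$\Big| \int g F(V) \Delta \bar{Z} \Big| \lesssim A \int g |V|^{2} |\nabla V| + |\nabla g| |V|^{3} \lesssim A \lambda^{13} \Big( \int g |V|^{4} \Big)^{1/2} + A.$$
Integration in $\tau$ gives $(\ref{4.7})$.

It remains to justify $(\ref{4.11})$, since $V$ is only in $H^{1}$ and $Z_{\tau}$ is unbounded. Replace $V$ by $P_{\leq n} V$, and multiply the potential term of $\E'$ by $\chi(y/n')$. By Lemma \ref{llwp}, $\nabla V \in L_{\tau}^{2}(L^{2} \cap L^{6})$, $\N \in L_{\tau}^{\infty} L^{2}$ and $\nabla \N \in L_{\tau}^{\infty}(L^{6/5} + L^{2})$. We may therefore let $n \rightarrow \infty$ in the time-integrated identity. Then discard the nonpositive term, integrate by parts as above, and let $n' \rightarrow \infty$. Each remaining integrand is dominated by an integrable function. \done

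\section{A Spacetime Estimate}
The bounds $(\ref{4.3})$ alone give $Q_{3} \lesssim \lambda^{17}$ and $Q_{4} \lesssim \lambda^{26}$. To use Theorem \ref{tinc} we need $Q_{3}$ well below $\lambda^{15}$ and $Q_{4}$ well below $\lambda^{26}$.

\begin{theorem}\label{tst}
Assume $(\ref{4.1})$, $(\ref{4.3})$ and $Q_{3} \leq \lambda^{15}$. Then
\begin{equation}\label{5.1}
Q_{3} \lesssim A^{1/6} \lambda^{15 - 1/3}, \qquad Q_{4} \lesssim A^{1/3} \lambda^{26 - 1/3}.
\end{equation}
\end{theorem}

\pf \textbf{Step 1, the local conservation laws.} Put
$$\rho = |V|^{2}, \qquad p = 2 \im (\bar{V} \nabla V), \qquad \Sigma_{jk} = 4 \re (\partial_{j} \bar{V} \partial_{k} V).$$
If $V \in C_{\tau} H^{1}$ solves $i V_{\tau} + \Delta V = G \in L_{\tau}^{\infty} L^{2}$, then in the sense of distributions
$$\rho_{\tau} + \operatorname{div} p = 2 \im (\bar{V} G), \qquad p_{\tau} + \operatorname{div} \Sigma = \nabla \Delta \rho + 4 \re (\bar{G} \nabla V) - 2 \nabla \re (\bar{V} G).$$
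This is a direct computation for smooth $V$, and follows in general by mollifying the linear equation. Take $G = \N + f$. By the chain rule,
$$2 \re (\bar{\N} \nabla V) = \nabla (gW) - W \nabla g - g \, \partial_{Z} W \cdot \nabla Z.$$
Hence
\begin{equation}\label{5.2}
\begin{aligned}
\rho_{\tau} + \operatorname{div} p &= 2 \im (\bar{V} (\N_{1} + f)), \\
p_{\tau} + \operatorname{div} \Sigma + \nabla (g |V|^{4}) &= \nabla \Delta \rho + \nabla \Pi + \beta,
\end{aligned}
\end{equation}
where
$$\Pi = 2g W_{1} - 2 \re (\bar{V}(\N_{1} + f)), \qquad \beta = -2 W \nabla g - 2g \, \partial_{Z} W \cdot \nabla Z + 4 \re (\bar{f} \nabla V).$$
By $(\ref{4.10})$, both $\Pi$ and the right side of the first equation have $L^{1}(I \times \R^{3})$ norm $O(A \lambda^{8})$. By $(\ref{4.2})$, $(\ref{4.4})$ and $(\ref{4.9})$,
$$\| \beta \|_{L^{1}(I \times \R^{3})} \lesssim 1 + A Q_{3} + A^{2} \lambda + A \lambda^{13} \lesssim A \lambda^{15}.$$

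\noindent \textbf{Step 2, mollification.} The term $\nabla \Delta \rho$ is not the divergence of a nonnegative tensor. We treat it as an error, after averaging at the scale $\ell = \lambda^{-3}$. Fix $0 \leq \phi \in C_{c}^{\infty}(\R^{3})$ with $\phi \geq 1$ on $[-1,1]^{3}$. A subscript $\ell$ denotes convolution in $y$ with $\ell^{-3} \phi(y/\ell)$. Define
$$S = 1_{I}(\tau) \begin{pmatrix} \rho_{\ell} & p_{\ell}^{T} \\ p_{\ell} & \Sigma_{\ell} + (g |V|^{4})_{\ell} \, \mathrm{Id} \end{pmatrix}.$$
Without the term $g|V|^{4}$, this is an average of real Gram matrices of the four numbers $V, -2i \partial_{1} V, -2i \partial_{2} V, -2i \partial_{3} V$. So $S$ is nonnegative, and taking the Schur complement gives
$$\det S \geq \rho_{\ell} \, (g |V|^{4})_{\ell}^{3} \qquad \text{on } I \times \R^{3}.$$
The divergence of $S$ consists of the mollified right sides of $(\ref{5.2})$ and the jumps at the endpoints of $I$. For the first row its total variation is $O(A \lambda^{8})$. Since $\| p \|_{1} \leq 2 \| V \|_{2} \| \nabla V \|_{2} \lesssim \lambda^{17}$, for the other rows it is at most a constant times
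$$\lambda^{17} + \ell^{-3} \lambda^{8} + \ell^{-1} A \lambda^{8} + A \lambda^{15} \lesssim \lambda^{17}.$$
Theorem \ref{tserre} now gives
\begin{equation}\label{5.3}
\int_{I} \int \rho_{\ell}^{1/3} (g |V|^{4})_{\ell} \, dy d\tau \lesssim A^{1/3} \lambda^{59/3}.
\end{equation}

\noindent \textbf{Step 3, heavy and light cubes.} Tile $\R^{3}$ by cubes $K$ of side $\ell$, and put
$$m_{K}(\tau) = \int_{K} |V|^{2}, \qquad e_{K}(\tau) = \int_{K} |\nabla V|^{2} + \ell^{-2} |V|^{2}.$$
Then $\sum m_{K} \lesssim \lambda^{8}$ and $\sum e_{K} \lesssim \lambda^{26}$. On $K$ we have $\rho_{\ell} \geq \ell^{-3} m_{K}$ and $(g|V|^{4})_{\ell} \geq \ell^{-3} \int_{K} g |V|^{4}$. Therefore $(\ref{5.3})$ implies
$$\int_{I} \sum_{K} m_{K}^{1/3} \int_{K} g |V|^{4} dy d\tau \lesssim A^{1/3} \lambda^{50/3}.$$
Let $\delta > 0$. Call $K$ heavy at time $\tau$ if $m_{K}(\tau) > \delta$, and light otherwise. The heavy cubes contribute $O(A^{1/3} \delta^{-1/3} \lambda^{50/3})$ to $Q_{4}$. By Cauchy--Schwarz and the mass bound, they contribute $O(A^{1/6} \delta^{-1/6} \lambda^{37/3})$ to $Q_{3}$.

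On the light cubes we use the Sobolev inequality $\| V \|_{L^{6}(K)}^{2} \lesssim e_{K}$ and interpolate:
\begin{align*}
\sum_{\text{light}} \int_{K} |V|^{4} &\lesssim \sum_{\text{light}} m_{K}^{1/2} e_{K}^{3/2} \lesssim \delta^{1/2} \lambda^{39}, \\
\sum_{\text{light}} \int_{K} |V|^{3} &\lesssim \delta^{1/2} \sum_{K} m_{K}^{1/4} e_{K}^{3/4} \lesssim \delta^{1/2} \lambda^{43/2}.
\end{align*}
Choosing $\delta = \lambda^{-27}$ gives $Q_{4} \lesssim A^{1/3} \lambda^{77/3} + \lambda^{51/2}$. Choosing $\delta = \lambda^{-14}$ gives $Q_{3} \lesssim A^{1/6} \lambda^{44/3} + \lambda^{29/2}$. This proves $(\ref{5.1})$. \done

\section{Iteration over Dyadic Times}
For a solution of $(\ref{3.1})$ with far field $\varphi$, define
\begin{equation}
\Theta_{\lambda}(t) = \max \Big\{ \frac{\| v \|_{2}^{2}}{\lambda^{8} t^{1/2}}, \frac{P(t,v)}{\lambda^{26} t^{3/2}} \Big\}, \qquad v = u(t) - z_{\lambda^{7} \sqrt{t}, \sqrt{t}}.
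\end{equation}
This quantity is invariant under $(\ref{1.2})$. By $(\ref{2.8})$, for fixed $t$ it tends to zero as $\lambda \rightarrow \infty$.

\begin{theorem}\label{tstep}
Let $\lambda \geq \lambda_{0}$ and $L \geq \lambda^{50}$, and suppose $\Theta_{\lambda}(t_{0}) \leq 1$. Then the solution extends to $[t_{0}, 2t_{0}]$, and on this interval
\begin{equation}\label{6.2}
\| u(t) - \varphi \|_{2} \lesssim \lambda^{4} t^{1/4}, \qquad t^{1/8} \| u(t) \|_{4} + t^{1/4} \| u(t) \|_{6} \lesssim \lambda^{13}.
\end{equation}
Moreover,
\begin{equation}\label{6.3}
\Theta_{\mu}(2t_{0}) \leq 0.9 \qquad \text{for all } \mu \in [0.99 \lambda, \lambda].
\end{equation}
\end{theorem}

\pf Rescale so that $t_{0} = 1$, and take $z$ as in $(\ref{4.1})$. At $\tau = -1$ we have $\| V \|_{2}^{2} \leq \lambda^{8}$ and $\E \leq \lambda^{26}$. As long as $(\ref{4.3})$ holds and $Q_{3} \leq \lambda^{15}$, Theorems \ref{tinc} and \ref{tst} give
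$$Q_{3} \leq C A^{1/6} \lambda^{-1/3} \lambda^{15},$$
$$\| V \|_{2}^{2} \leq (1 + C A^{7/6} \lambda^{-1/3}) \lambda^{8}, \qquad \E \leq (1 + C A^{7/6} \lambda^{-1/6}) \lambda^{26}.$$
Since $\lambda \geq C_{0} A^{7}$, these improve all three hypotheses when $C_{0}$ is large. By continuity and Lemma \ref{llwp}, the solution exists on $[-1, -1/2]$, with $\| V \|_{2}^{2} \leq 1.05 \lambda^{8}$ and $\E \leq 1.05 \lambda^{26}$. Then $(\ref{6.2})$ follows from $(\ref{2.3})$, Lemma \ref{lz} and interpolation.

At $t = 2$, replace $z$ by $z_{\mu^{7} \sqrt{2}, \sqrt{2}}$. By $(\ref{2.8})$, this changes $\| v \|_{2}$, $\| Jv \|_{2}$ and $\| w^{1/4} v \|_{4}$ by $O(A \lambda^{7/2})$, $O(A \lambda^{21/2})$ and $O(A)$ respectively. The new $v$ therefore satisfies $\| v \|_{2}^{2} \leq 1.1 \lambda^{8}$ and $P(2,v) \leq 1.1 \lambda^{26}$. Hence
$$\Theta_{\mu}(2) \leq 1.1 \max \{ 2^{-1/2} (0.99)^{-8}, \, 2^{-3/2} (0.99)^{-26} \} < 0.9. \qquad \Box$$

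\noindent For $(\ref{1.1})$ the condition on $L$ always holds. Thus
\begin{equation}\label{6.4}
\lambda \geq \lambda_{0}, \quad \Theta_{\lambda}(t) \leq 1 \qquad \Longrightarrow \qquad \Theta_{\max \{ 0.99 \lambda, \lambda_{0} \}}(2t) \leq 1.
\end{equation}
Starting from a sufficiently large $\lambda$ and iterating gives a bound that does not depend on the initial size of the solution.

\begin{corollary}\label{cuniv}
Every solution of $(\ref{1.1})$ with far field $\varphi \in X$ extends to $t = + \infty$. It satisfies $(\ref{6.2})$ with $\lambda = \lambda_{0}$ for all sufficiently large $t$.
\end{corollary}

\noindent \emph{Proof of the first part of Theorem \ref{tmain}:} Let $t_{n} = 2^{-n}$. Let $u_{n}$ be the solution with far field $\varphi$ and $u_{n}(t_{n}) = z_{\lambda_{0}^{7} \sqrt{t_{n}}, \sqrt{t_{n}}}$, so that $\Theta_{\lambda_{0}}(t_{n}) = 0$. By $(\ref{6.4})$, $u_{n}$ exists on $[t_{n}, \infty)$ and satisfies $(\ref{6.2})$ with $\lambda = \lambda_{0}$. The proof of Theorem \ref{tstep} also bounds the transforms $V_{n}$ of $u_{n} - z_{1,1}$ in $L_{\tau}^{\infty} H^{1}$ on each compact interval, uniformly in $n$. By $(\ref{3.2})$, $\partial_{\tau} V_{n}$ is bounded in $L_{\tau}^{\infty} H^{-1}$.

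A subsequence therefore converges weakly in $H^{1}$ at each time, and strongly in $L_{y}^{4}$ on bounded sets, locally uniformly in $\tau$. The limit solves $(\ref{3.2})$. It defines a solution with far field $\varphi$, and $(\ref{6.2})$ passes to the limit. Since $\lambda_{0} = C_{0} A^{7}$, this is $(\ref{1.6})$. \done

\section{Self-similar Solutions}
Let $\varphi \in X$ be homogeneous of degree $-1$. Fix $\lambda = \lambda_{0}$, $z = z_{\lambda^{7}, 1}$, and a finite $L \geq \lambda^{50}$. By homogeneity, $z_{\lambda^{7} \sqrt{t}, \sqrt{t}}(x) = t^{-1/2} z(x/\sqrt{t})$. The function $t^{-1/2} U(x/\sqrt{t})$ solves $(\ref{3.1})$ exactly when
\begin{equation}\label{7.1}
\mathcal{L} U = \sigma \chi(x/L) F(U), \qquad \mathcal{L} = \Delta - \frac{i}{2} (1 + x \cdot \nabla).
\end{equation}
Let $\mathcal{H}$ be the space with norm $\| \Phi \|_{2} + \| J(1) \Phi \|_{2}$. It embeds in $H_{loc}^{1}$.

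\begin{lemma}\label{lres}
There is a linear operator $\mathcal{R}$ on $\mathcal{H}$ with $\mathcal{L} \mathcal{R} \Gamma = \Gamma$ and
\begin{equation}\label{7.2}
\| \mathcal{R} \Gamma \|_{2} \lesssim \| \Gamma \|_{2}, \qquad \| J(1) \mathcal{R} \Gamma \|_{2} \lesssim \| J(1) \Gamma \|_{2}.
\end{equation}
It is bounded from $\mathcal{H}$ to $H_{loc}^{2}$. Furthermore,
\begin{equation}\label{7.3}
\| \mathcal{L} z \|_{2} \lesssim A \lambda^{7/2}, \qquad \| J(1) \mathcal{L} z \|_{2} \lesssim A \lambda^{21/2}.
\end{equation}
\end{lemma}

\pf Put $G(t,x) = t^{-3/2} \Gamma(x/\sqrt{t})$. Then $\| G(t) \|_{2} = t^{-3/4} \| \Gamma \|_{2}$ and $\| JG(t) \|_{2} = t^{-1/4} \| J(1) \Gamma \|_{2}$, and both are integrable at $t = 0$. The function $-i \int_{0}^{t} e^{i(t - t') \Delta} G(t') dt'$ is self-similar. Let $\mathcal{R} \Gamma$ be its value at $t = 1$. Then $\mathcal{L} \mathcal{R} \Gamma = \Gamma$ and $(\ref{7.2})$ holds. The $H_{loc}^{2}$ bound follows from interior elliptic regularity.

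For $(\ref{7.3})$, note that $1 + x \cdot \nabla$ annihilates $x/|x|^{2}$. Hence
$$(1 + x \cdot \nabla) z = - \big( x \cdot \nabla [\chi(x/\lambda^{7})] \big) \frac{x}{|x|^{2}} \cdot b_{1} + \kappa_{\lambda^{7}} \cdot (x \cdot \nabla b_{1}).$$
The first term and its gradient are $O(A \lambda^{-7})$ and are supported in $|x| \leq 2 \lambda^{7}$. Since $b$ is homogeneous of degree zero, $b_{h}(x) = b_{1}(x/h)$. So $x \cdot \nabla b_{1} = - \partial_{h} b_{h} |_{h = 1}$ is obtained from $b$ by a smooth multiplier supported in $1 \leq |\xi| \leq 2$, and has $H^{1}$ norm $O(A)$. Together with $(\ref{2.7})$ this gives $(\ref{7.3})$. \done

\noindent \emph{Proof of the second part of Theorem \ref{tmain}:} Let $\mathcal{B} \subset \mathcal{H}$ be the real Banach space of $H^{1}$ functions supported in $|x| \leq 2L$. For $\Gamma \in \mathcal{B}$ put
$$\Phi = \mathcal{R} (\Gamma - \mathcal{L} z), \qquad U = z + \Phi, \qquad \mathcal{T}(\Gamma) = \chi(x/L) F(U).$$
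Then $\mathcal{L} U = \Gamma$, so $U$ solves $(\ref{7.1})$ whenever $\Gamma = \sigma \mathcal{T}(\Gamma)$. Since $H_{loc}^{2}$ is an algebra, Lemma \ref{lres} shows that $\mathcal{T}$ is continuous from $\mathcal{B}$ to $H^{2}$ and bounded on bounded sets. By Rellich's theorem, $\mathcal{T} : \mathcal{B} \rightarrow \mathcal{B}$ is completely continuous.

Let $\mathcal{C}$ be the connected component containing $(0,0)$ of
$$\{ (\sigma, \Gamma) \in [0,1] \times \mathcal{B} : \Gamma = \sigma \mathcal{T}(\Gamma) \}.$$
By the Leray--Schauder continuation theorem (see \cite{Ra}), $\mathcal{C}$ is unbounded or contains a point with $\sigma = 1$.

Each point of $\mathcal{C}$ gives a self-similar solution of $(\ref{3.1})$ with far field $\varphi$. For this solution $\Theta_{\lambda}(t)$ is independent of $t$, and it depends continuously on $(\sigma, \Gamma)$. By $(\ref{6.3})$ it cannot take a value in $(0.9, 1]$. At $(0,0)$ it is $O(A^{2} \lambda^{-1})$, by $(\ref{7.2})$ and $(\ref{7.3})$, and hence less than $0.9$. Since $\mathcal{C}$ is connected, $\Theta_{\lambda} \leq 0.9$ on $\mathcal{C}$. In particular,
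\begin{equation}\label{7.4}
\| \Phi \|_{2} \leq \lambda^{4}, \qquad \| J(1) \Phi \|_{2} \leq 2 \lambda^{13}.
\end{equation}
So $U$ is bounded in $H_{loc}^{1}$, and $F(U)$ in $L_{loc}^{2}$. By $(\ref{7.1})$, $U$ is bounded in $H_{loc}^{2}$, and therefore $\Gamma = \sigma \mathcal{T}(\Gamma)$ is bounded in $\mathcal{B}$. Thus $\mathcal{C}$ is bounded and reaches $\sigma = 1$.

We have found a solution $U_{L} = z + \Phi_{L}$ of $(\ref{7.1})$ with $\sigma = 1$, and $(\ref{7.4})$ is uniform in $L$. Along a sequence $L \rightarrow \infty$, $\Phi_{L}$ converges weakly in $\mathcal{H}$ and strongly in $L_{loc}^{4}$. The limit $U = z + \Phi$ solves $\mathcal{L} U = F(U)$ and obeys $(\ref{7.4})$. It is smooth by elliptic regularity. The solution $t^{-1/2} U(x/\sqrt{t})$ has far field $\varphi$, and $(\ref{1.6})$ follows from $(\ref{7.4})$, $(\ref{2.3})$ and Lemma \ref{lz}. \done

\section{Scattering}
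Both remaining theorems use a simple mass estimate. Let $u$ solve $(\ref{1.1})$, and let $\zeta \in L^{4} \cap L^{\infty}$ be independent of time, with $\Delta \zeta \in L^{2}$ and $u - \zeta \in C_{t} L^{2}$. Then
$$(i \partial_{t} + \Delta)(u - \zeta) = |u|^{2} (u - \zeta) + |u|^{2} \zeta - \Delta \zeta.$$
The potential $|u|^{2}$ is real, so for $t_{1} \leq t$,
\begin{equation}\label{8.1}
\| u(t) - \zeta \|_{2} \leq \| u(t_{1}) - \zeta \|_{2} + \| \zeta \|_{\infty} \int_{t_{1}}^{t} \| u \|_{4}^{2} dt' + (t - t_{1}) \| \Delta \zeta \|_{2}.
\end{equation}

\noindent \emph{Proof of Theorem \ref{tscat}:} By time reversal it suffices to treat $t \geq 0$. By Lemma \ref{lpers}, $u$ has far field $\varphi$ on $(0, T_{\ast})$. Fix $t_{0} \in (0, T_{\ast})$. By Corollary \ref{cuniv} and the uniqueness in Lemma \ref{llwp}, there is $B \geq 1 + \| u_{0} \|_{\dot{H}^{1/2}}$ such that
\begin{equation}\label{8.2}
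\| u(t) \|_{6} \leq B t^{-1/4}, \qquad \int_{0}^{t} \| u \|_{4}^{2} dt' \leq B^{2} t^{3/4}, \qquad t_{0} \leq t < T_{\ast}.
\end{equation}
For $T \in 2^{\mathbf{Z}}$ let $\zeta = P_{\leq T^{-1/2}} u_{0}$, and put
$$c(T) = \sum_{N \in 2^{\mathbf{Z}}} \min \{ N \sqrt{T}, (N \sqrt{T})^{-1} \}^{1/4} \| P_{N} u_{0} \|_{\dot{H}^{1/2}}.$$
By Schur's test, $\sum_{T} c(T)^{2} \lesssim \| u_{0} \|_{\dot{H}^{1/2}}^{2}$. By Bernstein's inequality,
$$T^{-1/4} \| u_{0} - \zeta \|_{2} + T^{3/4} \| \Delta \zeta \|_{2} + T^{1/8} \| \zeta \|_{4} + T^{1/4} \| \zeta \|_{6} + T^{1/2} \| \zeta \|_{\infty} \lesssim c(T).$$
Let $t \in [T, 2T] \cap [t_{0}, T_{\ast})$. Then $(\ref{8.1})$ with $t_{1} = 0$ and $(\ref{8.2})$ give
$$\| u(t) - \zeta \|_{2} \lesssim B^{2} c(T) T^{1/4}, \qquad \| u(t) - \zeta \|_{6} \lesssim B T^{-1/4}.$$
Since $\| f \|_{4}^{8} \leq \| f \|_{2}^{2} \| f \|_{6}^{6}$, it follows that $\| u(t) \|_{4}^{8} \lesssim B^{10} c(T)^{2} T^{-1}$. Integrating in $t$ and summing over $T$,
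\begin{equation}\label{8.3}
\int_{t_{0}}^{T_{\ast}} \| u(t) \|_{4}^{8} dt \lesssim B^{10} \| u_{0} \|_{\dot{H}^{1/2}}^{2}.
\end{equation}
Theorem \ref{tloc} now gives global existence and scattering.

Suppose next that $u_{0} \in X$. Take $\varphi = u_{0}$ and $A = 1 + \| u_{0} \|_{X}$. For all small $t$, the $L_{t}^{8} L_{x}^{4}$ norm of $u$ on $[0,t]$ is at most $1$. Rescale $[0,t]$ to $[0,1]$ and apply Lemma \ref{lpers} and $(\ref{2.8})$. This gives $\lambda_{1} = \lambda_{1}(A) \geq \lambda_{0}$ such that $\Theta_{\lambda_{1}}(t) \leq 1$ for all small $t$. Given any $t > 0$, iterate $(\ref{6.4})$ from time $2^{-n} t$ with $n$ large. We obtain $\Theta_{\lambda_{0}}(t) \leq 1$.

By $(\ref{6.2})$, the bounds $(\ref{8.2})$ then hold for every $t_{0} > 0$, with $B \lesssim A^{91} + \| u_{0} \|_{\dot{H}^{1/2}}$. Letting $t_{0} \rightarrow 0$ in $(\ref{8.3})$ proves $(\ref{1.9})$. \done

\noindent \emph{Proof of Theorem \ref{tstab}:} Take $\epsilon_{0} \leq 1$ and apply Corollary \ref{cuniv} with $A = 1$. There is $t_{1}$ such that $\| u(t) \|_{4} \lesssim t^{-1/8}$ and $\| u(t) \|_{6} \lesssim t^{-1/4}$ for $t \geq t_{1}$, with absolute constants. Fix $t \geq t_{1}$ and let $\zeta = z_{\sqrt{t}, \sqrt{t}}$. By Lemma \ref{lz} and scaling,
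$$t^{-1/4} \| \varphi - \zeta \|_{2} + t^{3/4} \| \Delta \zeta \|_{2} + t^{1/8} \| \zeta \|_{4} + t^{1/4} \| \zeta \|_{6} + t^{1/2} \| \zeta \|_{\infty} \lesssim \epsilon_{0}.$$
So $(\ref{8.1})$ gives $\| u(t) - \zeta \|_{2} \leq \| u(t_{1}) - \varphi \|_{2} + C \epsilon_{0} t^{1/4}$. Interpolate with the $L^{6}$ bound, and argue in the same way for $u'$. There is $t_{2}$ such that
\begin{equation}\label{8.4}
\| u(t) \|_{4} + \| u'(t) \|_{4} \lesssim \epsilon_{0}^{1/4} t^{-1/8}, \qquad t \geq t_{2}.
\end{equation}

The kernel $t^{-1/8} |t - t'|^{-3/4} t'^{-1/8}$ defines a bounded operator on $L^{2}(0, \infty)$, by Schur's test with the weight $t^{-1/2}$. By $(\ref{2.1})$ and the $TT^{\ast}$ argument, the homogeneous and inhomogeneous Strichartz estimates therefore hold for the norm $\| t^{-1/8} \cdot \|_{L_{t}^{2} L_{x}^{4}}$ and its dual $\| t^{1/8} \cdot \|_{L_{t}^{2} L_{x}^{4/3}}$. Let $d = u - u'$. By $(\ref{8.4})$, on any interval $[t_{2}, T]$,
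$$\| t^{1/8} (F(u) - F(u')) \|_{L_{t}^{2} L_{x}^{4/3}} \lesssim \epsilon_{0}^{1/2} \| t^{-1/8} d \|_{L_{t}^{2} L_{x}^{4}},$$
and hence
$$\| t^{-1/8} d \|_{L_{t}^{2} L_{x}^{4}} \lesssim \| d(t_{2}) \|_{2} + \epsilon_{0}^{1/2} \| t^{-1/8} d \|_{L_{t}^{2} L_{x}^{4}}.$$
The left side is finite, so for small $\epsilon_{0}$ it is bounded uniformly in $T$. The dual estimate then shows that $e^{-it \Delta} d(t)$ is Cauchy in $L^{2}$ as $t \rightarrow \infty$.

If $\varphi$ is homogeneous, Theorem \ref{tmain} provides a self-similar solution. The difference of two such solutions satisfies $\| d(t) \|_{2} = t^{1/4} \| d(1) \|_{2}$, which is bounded only if $d = 0$. \done

\end{document}
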